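\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sH}{\mathscr H}
\newcommand{\one}{\mathbf 1}
\newcommand{\toP}{\overset{\mathbb P}{\longrightarrow}}

\title{Optimal paths and the minimum spanning tree of preferential attachment graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
Give independent continuous weights to the edges of the affine preferential attachment graph with $n$ vertices, outdegree $m\ge2$ and power-law exponent $\tau>2$. Its minimum spanning tree records how the percolation clusters merge as the retention probability grows, and its paths are the optimal paths under strong disorder. We prove that the distance between two typical vertices of this tree is asymptotic to an explicit multiple of $\log n$ if $\tau<3$, to $\frac14(\log n)^2$ in the Barab\'asi--Albert case $\tau=3$, and to an explicit multiple of $(\log n)^4$ if $\tau>3$. The diameter has the same order. The proof follows the giant component through the whole barely supercritical phase and obtains sharp estimates for the subcriticality of its complement.
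\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

If the edges of a graph carry independent uniform weights, then those of weight at most $p$ form a bond percolation with parameter $p$. Raising $p$ and keeping only the edges that join different clusters produces the minimum spanning tree. The path between two vertices in this tree minimises the largest weight encountered. Physicists call it the \emph{optimal path under strong disorder}, and finding its length is one of the main motives for studying critical percolation on random graphs.

For static graphs with power-law exponent $\tau$, Braunstein, Buldyrev, Cohen, Havlin and Stanley~\cite{BBCHS} predicted lengths of order $n^{1/3}$ for $\tau>4$ and $n^{(\tau-3)/(\tau-1)}$ for $3<\tau<4$. For $\tau<3$ they fitted $(\log n)^{\tau-1}$ to simulations, warning that this might be a crossover effect. The order $n^{1/3}$ and a scaling limit were established for the complete graph in~\cite{ABR,ABGM}. Bhamidi and Sen~\cite{BS} found the scaling limit for rank-one graphs with $3<\tau<4$. In these models the distances are created in the critical window and remain random after scaling.

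Percolation on growing graphs is very different. Riordan~\cite{Rio} computed the exponentially small density of the giant in the Barab\'asi--Albert case, and Hazra, van der Hofstad and Ray~\cite{HHR} found the threshold $p_c$ for affine preferential attachment. Banerjee et al.~\cite{BBHR} describe the subcritical phase of uniform attachment. Critical windows have been located for a simplified model with independent edges: by Jorritsma, Maillard and M\"orters~\cite{JMM} for $\tau>3$, and by M\"orters and Sch\"atze~\cite{MS} for $\tau<3$. The latter paper, which is our starting point, also finds the size of the `tiny giant' above the window. All these results concern the sizes of clusters. To our knowledge, not even the order of the optimal path length has been determined for a growing graph model with cycles.

\subsection{Description of the results}

We solve the optimal path problem to first order for the classical preferential attachment graph, with its dependent edges, for all parameters with $m\ge2$. The answer has the following features.
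\begin{itemize}
\item The optimal path has length of order $\log n$, $(\log n)^2$ or $(\log n)^4$, according as $\tau<3$, $\tau=3$ or $\tau>3$. It is never polynomial, however light the tail of the degrees.
\item The length obeys a law of large numbers with an explicit constant. For the Barab\'asi--Albert graph the constant is $\frac14$ for every $m$.
\item The critical window contributes a vanishing fraction of the path. The length accumulates over the barely supercritical phase, according to an explicit profile.
\end{itemize}

\subsection{Overview of the proofs}

Let $\sC_p$ be the cluster of the oldest vertex at level $p$. As in~\cite{ABR}, we raise $p$ in small steps and control the paths by which new vertices join $\sC_p$. Slightly above $p_c$ the cluster contains most vertices with index below $ne^{-\Lambda}$ and few of the later ones, for an explicit $\Lambda=\Lambda(p)$. The critical window is at $\Lambda\approx\log n$.

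\subsubsection{Counting paths outside the giant.}
Paths outside $\sC_p$ are counted by powers of a positive operator. If its top eigenvalue is $1-g$, then the optimal path spends about $1/g$ steps in each cluster that it crosses at level $p$. This picture is familiar from invasion percolation on trees~\cite{AGHS,GH}. We turn it into a supermartingale that bounds the moment generating function of the depth of a typical vertex. The bound is accurate up to a factor $n^{o(1)}$ at the origin, so it controls \emph{both} tails. A second moment estimate shows that two typical paths merge only near the root.

\subsubsection{The exponents below three.}
Paths alternate between hubs and young connectors, as in the core graph of~\cite{MS}. The operator reduces to a $2\times2$ matrix, $g$ is of order one, and the length is of order $\log n$.

\subsubsection{The exponents three and above.}
We bound $\sC_p$ from below by a travelling front in logarithmic time. For $\tau>3$ it has the sinusoidal tail known from near-critical killed branching processes~\cite{BBS,JMM}. The derivative of the front solves the linearised equation, and its tail is that of the front translated by exactly two units. Hence the complement of $\sC_p$ stays subcritical until $\Lambda$ has dropped by two. This gives $g\sim2|d\log p/d\Lambda|$, which is of order $\Lambda^{-1}$ for $\tau=3$ and $\Lambda^{-3}$ for $\tau>3$. Integrating $1/g$ up to $\Lambda=\log n$ explains the exponents $2$ and $4$.

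\section{Statement of the results}

\subsection{Preferential attachment graphs with edge weights.}

Fix an integer $m\ge2$ and a real $\delta>-m$. The graph $\mathscr G_2$ has $m$ edges from vertex $2$ to vertex $1$. To obtain $\mathscr G_j$ from $\mathscr G_{j-1}$, add a vertex $j$ and attach $m$ edges one after the other. Each edge chooses a vertex $i<j$ with probability proportional to the current degree of $i$ plus $\delta$. We call $j$ its \emph{tail} and $i$ its \emph{head}. This is the sequential model of~\cite{BBCS}, and $\delta=0$ is the Barab\'asi--Albert rule. Put
\begin{gather*}
\tau=3+\frac\delta m,\qquad \gamma=\frac1{\tau-1},\qquad a=\frac12-\gamma,\qquad \nu=1+\frac1{m+\delta},\\
m_*=\sqrt{\nu m(m-1)},\qquad p_c=\frac{a\vee0}{(1-\gamma)(m+m_*)}<\frac14 .
\end{gather*}
The edges of $\mathscr G_n$ carry independent weights with a common continuous law, which we may take to be uniform on $[0,1]$. Let $\mathscr T_n$ be the minimum spanning tree and $d(i,j)$ the number of edges on its path from $i$ to $j$. An edge is \emph{$p$-open} if its weight is at most $p$, and \emph{$p$-closed} otherwise. Let $\sC_p$ be the $p$-open cluster of vertex $1$. By Kruskal's algorithm, $\mathscr T_n$ restricted to $\sC_p$ is a tree of $p$-open edges.

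\subsection{The main result: The length of optimal paths.}

\begin{theorem}\label{main}
Let $o_1,o_2$ be independent uniform vertices of $\mathscr G_n$.
\begin{enumerate}
\item[(I)] If $2<\tau<3$, then
$$\frac{d(o_1,o_2)}{\log n}\toP\frac{4(\tau-2)}{(\tau-1)(3-\tau)}.$$
\item[(II)] If $\tau=3$, then
$$\frac{d(o_1,o_2)}{(\log n)^2}\toP\frac14 .$$
\item[(III)] If $\tau>3$, then
$$\frac{d(o_1,o_2)}{(\log n)^4}\toP\frac1{32\pi^2}\Big(\frac{\tau-3}{\tau-1}\Big)^2\frac{m_*}{m+m_*}.$$
\end{enumerate}
In each case the diameter of $\mathscr T_n$, divided by the same power of $\log n$, is tight in $(0,\infty)$.
\end{theorem}

The second result says at which levels the length is created.

\begin{theorem}\label{profile}
Let $\theta\in(0,1)$. In the cases \emph{(I), (II), (III)} let $p_n$ equal, respectively,
$$n^{\theta\frac{\tau-3}{2\tau-2}},\qquad \frac1{\theta\log n}\log\frac{m+1}{m-1},\qquad p_c+\frac{\pi^2}{2a(1-\gamma)m_*(\theta\log n)^2}.$$
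Then the proportion of the edges of the tree path from $o_1$ to $o_2$ that lie inside $\sC_{p_n}$ converges in probability to $1-\theta$, $1-\theta^2$ and $1-\theta^4$, respectively.
\end{theorem}

\noindent\emph{Remarks:}
\begin{itemize}
\item[(i)] In case (I), the value $\theta=1$ gives the scale of the critical window in~\cite{MS}.
\item[(ii)] For fixed $p>p_c$ the cluster $\sC_p$ contains a positive proportion of the vertices with high probability, see the proof of Lemma~\ref{far}. So Theorem~\ref{main} also holds for the minimum spanning tree of $\sC_p$, with the same constants.
\item[(iii)] The fit $(\log n)^{\tau-1}$ of~\cite{BBCHS} was made for a static model. For preferential attachment it gives the right exponent at $\tau=3$, but not for $\tau<3$.
\item[(iv)] We do not identify a constant for the diameter.
\end{itemize}

\section{Proofs}

Write $L=\log n$, and let $q=0,1,3$ in the cases (I), (II), (III). With a level $p$ we associate $b=(1-\gamma)p$, and likewise $b_c$ with $p_c$ and $\tilde b$ with $\tilde p$. Inequalities between vectors or matrices hold entrywise, and a scalar added to a vector or matrix is added to every entry. The positive constants $c,C$ may change from line to line. Put
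$$\kappa=\tfrac1{20}\min(\gamma,1-\gamma),\qquad J=\big\lceil e^{(\log L)^{1/2}}\big\rceil,\qquad R=e^{(\log L)^{2/3}},\qquad H=R^3 .$$
Then $(\log L)^C\ll J$ and $J^C\ll R$ for every $C$, while $H=L^{o(1)}$.

For $p$ slightly above $p_c$ let $\omega^2=b^2m_*^2-(a-bm)^2$, and define in the three cases
$$\Lambda(p)=\frac{2\log(1/p)}{2\gamma-1},\qquad \Lambda(p)=\frac1p\log\frac{m+1}{m-1},\qquad \Lambda(p)=\frac1\omega\Big(\pi-\arctan\frac\omega{a-bm}\Big).$$
In case (III) we have $\omega^2\sim2am_*(b-b_c)$. As $p\downarrow p_c$,
\begin{equation}\label{speed}
-\frac{d\log p}{d\Lambda}\sim c_*\Lambda^{-q},\qquad c_*=1\text{ in (II)},\qquad c_*=\frac{\pi^2(m+m_*)}{a^2m_*}\text{ in (III)}.
\end{equation}
Define $p_0$ by $\Lambda(p_0)=L-\log R$. The \emph{grid} consists of the levels $p_0\exp(rL^{-5})\le\bar p$ with $r=0,1,\dots$, followed by the level $1$. The constant $\bar p\in(\frac12,1)$ is chosen after Lemma~\ref{far}. There are at most $L^6$ grid levels.

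\subsection{The P\'olya representation}

We use the following description of $\mathscr G_n$, due to~\cite{BBCS} and given for all $\delta>-m$ in~\cite[Theorem 5.10]{vdH}. Let $\beta_1=1$, and for $j\ge2$ let $\beta_j$ be independent with law $\mathrm{Beta}(m+\delta,(2j-3)m+(j-1)\delta)$. Given these variables the heads of all edges are independent, and an edge with tail $j$ has head $i<j$ with probability $\beta_i\prod_{i<l<j}(1-\beta_l)$.

With $S_j=S_1\prod_{l=2}^j(1-\beta_l)^{-1}$ this probability equals $\chi_ik(i,j)$, where
$$\chi_i=\frac{\beta_iS_ii^\gamma}{1-\gamma},\qquad k(i,j)=\frac{(1-\gamma)i^{-\gamma}}{S_{j-1}} .$$
Set $S_0=1$. Let $\chi$ be a Gamma variable with shape $m+\delta$ and mean one, so that $\E\chi^2=\nu$. Put $G_r(y)=\E[\chi^re^{-\chi y}]$, and note that $G_r(y)\asymp(1+y)^{-r-m-\delta}$.

\begin{lemma}\label{env}
Almost surely $S_1$ can be chosen so that $S_j=j^{1-\gamma}(1+O(j^{-1/3}))$, $ci^{-C}\le\chi_i\le C\log(i+1)$, and
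\begin{equation}\label{lln}
\frac1{|B|}\sum_{i\in B}\chi_i^re^{-\chi_iy}=G_r(y)+O\big(j^{-1/4}(1+y)^{-r}\big)
\end{equation}
uniformly in $y\ge0$, $r\in\{0,1,2\}$ and intervals $B\subset[j,2j]$ with $|B|\ge j^{0.9}$.
\end{lemma}

\begin{proof}
Write $\beta_j$ as a ratio of Gamma variables. Concentration of the denominator gives $\beta_j=(1-\gamma)\chi_j^0j^{-1}(1+O(j^{-2/5}))$ almost surely, with independent copies $\chi_j^0$ of $\chi$. The law of the iterated logarithm and summation by parts give the expansion of $S_j$. Hence $\chi_i=\chi_i^0(1+O(i^{-1/3}))$, and the bounds on $\chi_i$ follow from the Borel--Cantelli lemma.

By the Dvoretzky--Kiefer--Wolfowitz inequality, for large $j$ the empirical distribution function of $(\chi_i^0)_{i\in B}$ is within $j^{-1/3}$ of that of $\chi$, for all $B$. The function $v\mapsto((1+y)v)^re^{-vy}$ has variation $O(\log^2j)$ on $[0,C\log j]$, and there it changes by $O(j^{-1/3}\log^2j)$ when $\chi_i^0$ is replaced by $\chi_i$. This gives~\eqref{lln}.
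\end{proof}

From now on we fix such a sequence $(\beta_j)$ and allow constants to depend on it. By dominated convergence it suffices to prove the theorems for the conditional law.

For functions $g,\phi\colon\{1,\dots,n\}\to[0,\infty)^2$ define
$$\K g(j)=\Big(\sum_{i<j}k(i,j)g_1(i),\ \sum_{l>j}k(j,l)g_2(l)\Big),\qquad \langle\phi,g\rangle=\sum_i\big(\phi_2(i)g_1(i)+\phi_1(i)g_2(i)\big).$$
The operator $\K$ is symmetric for this pairing, and so is multiplication by $2\times2$ matrices with equal diagonal entries. The continuous version of $\K/(1-\gamma)$ is
$$\I g(v)=\Big(v^{\gamma-1}\int_0^vr^{-\gamma}g_1(r)\,dr,\ v^{-\gamma}\int_v^\infty r^{\gamma-1}g_2(r)\,dr\Big).$$

Split $\{J,\dots,n\}$ into intervals, called \emph{blocks}, such that a block with first element $j$ has length between $j^{1-2\kappa}$ and $3j^{1-2\kappa}$. Let $\bar g(v)$ be the average of $g$ over the block containing $\lceil v\rceil$, and zero if there is no such block. If $g$ vanishes below $J$ and $i$ lies in the block $B$, then Lemma~\ref{env} gives
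\begin{equation}\label{disc}
p\K g(i)=b\,\I\big[(1+O(v^{-2\kappa}))\,\bar g\,\one_{\lceil v\rceil\notin B}\big](i)+O(b\,i^{-2\kappa})\,\bar g(i).
\end{equation}
The last term is the contribution of $B$ and is nonnegative. For $i<J$ the formula holds with $B=\emptyset$.

\subsection{Raising the level}

Let $\sH_p$ be generated by $\sC_p$ together with the labels, heads and weights of its $p$-open edges. These $\sigma$-fields increase with $p$. Let
$$x(j)=p\sum_{i<j,\ i\in\sC_p}\chi_ik(i,j)\le p,$$
and define the matrices
$$\hat D^p(i)=\one_{i\notin\sC_p}\begin{pmatrix}\frac{m\chi_i}{1-x(i)}&\chi_i^2\\[3pt] \frac{m(m-1)}{(1-x(i))^2}&\frac{m\chi_i}{1-x(i)}\end{pmatrix}.$$
This includes $p=0$, where $\sC_0=\{1\}$ and $x=0$. Let $c_p(i)$ be the number of $p$-closed edges with tail $i$, and put
$$\sigma^p(i)=\one_{i\in\sC_p}\Big(\chi_i,\ \frac{c_p(i)}{1-p}\Big),$$
with second entry zero if $p=1$.

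\begin{lemma}\label{step}
Let $p<p'\le1$, $z>0$, and let $Z\ge0$ be an $\sH_p$-measurable function on $\sC_p$. Extend it by $Z(i)=z^lZ(i_0)$ if the tree path from $i$ to $1$ first meets $\sC_p$ at $i_0$, after $l$ steps. Then, for deterministic $\phi\ge0$,
$$\E\big[\langle\phi,Z\sigma^{p'}\rangle\mid\sH_p\big]\le\Big\langle\phi+\frac{p'-p}{p'}\sum_{l\ge1}(zp'\K\hat D^p)^l\phi,\ Z\sigma^p\Big\rangle .$$
\end{lemma}

\begin{proof}
Given $\sH_p$, the unrevealed edges are independent. One with tail $j\in\sC_p$ is conditioned to be $p$-closed. It is therefore $p'$-open with head $i$ with probability $\frac{p'-p}{1-p}\chi_ik(i,j)$, and $p'$-closed with probability $\frac{1-p'}{1-p}$. In particular, the vertices of $\sC_p$ contribute at most $\langle\phi,Z\sigma^p\rangle$.

An edge with tail $j\notin\sC_p$ is conditioned not to be $p$-open with head in $\sC_p$. The probabilities that it is $p'$-open with head $i\in\sC_p$, that it is $p'$-open with head $i\notin\sC_p$, and that it is $p'$-closed are
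$$\frac{(p'-p)\chi_ik(i,j)}{1-x(j)},\qquad\frac{p'\chi_ik(i,j)}{1-x(j)},\qquad\frac{1-p'}{1-x(j)}.$$

Each new vertex is the end of a self-avoiding $p'$-open path $i_0,\dots,i_l$ with only $i_0$ in $\sC_p$. Sum over these paths, and for the second entry of $\sigma^{p'}$ also over a $p'$-closed edge with tail $i_l$. A vertex $i\notin\sC_p$ of the path receives the factor $\chi_i$ each time it is a head. It receives $m/(1-x(i))$ the first time it is a tail and $(m-1)/(1-x(i))$ the second time. The products of two such factors are the entries of $\hat D^p(i)$. So the new vertices contribute at most $\frac{p'-p}{p'}\sum_{l\ge1}\langle\phi,(zp'\hat D^p\K)^lZ\sigma^p\rangle$, and symmetry completes the proof.
\end{proof}

\subsection{The cluster at a fixed level}

For $(x,y)\in[0,1]\times[0,\infty)$ let
$$f(x,y)=\big(1-(1-x)^mG_1(y),\ m-m(1-x)^{m-1}G_0(y)\big).$$
Its Jacobian is
$$D(x,y)=\begin{pmatrix}m(1-x)^{m-1}G_1&(1-x)^mG_2\\ m(m-1)(1-x)^{m-2}G_0&m(1-x)^{m-1}G_1\end{pmatrix},\qquad A:=D(0,0).$$
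The entries of $D$ are nonnegative and nonincreasing. Hence $f$ is increasing, $f(\vartheta w)\ge\vartheta f(w)$ for $\vartheta\in[0,1]$, and $D(w)w\le f(w)$.

The next lemma keeps track of the accumulated exposure of each vertex to the cluster, in the spirit of Sellke's construction~\cite{Sel}.

\begin{lemma}\label{explore}
Let $p\le\bar p$. There is an $\sH_p$-measurable function $\mu$ supported on $\sC_p$, with $\mu_1(i)=\chi_i$ and $0\le\mu_2(i)\le m/(1-p)$ there, such that the following holds with probability at least $1-L^{-9}$ for large $n$. Write $u=(x,y)=p\K\mu$.
\begin{enumerate}
\item[(a)] If $i\notin\sC_p$, then $\chi_iy(i)\le\log^3(i\vee J)$.
\item[(b)] On every block, with first element $j$ and with $w$ the entrywise minimum of $u$ on the block,
\begin{align}
\bar\mu+j^{7\kappa-1}&\ge(1-j^{-\kappa})f(w),\label{lower}\\
\overline{\hat D^p}&\le D(w)+j^{-\kappa}\begin{pmatrix}(1+w_2)^{-1}&(1+w_2)^{-2}\\1&(1+w_2)^{-1}\end{pmatrix}.\label{upper}
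\end{align}
\end{enumerate}
\end{lemma}

\begin{proof}
We grow a set $V$, initially $\{1\}$. We keep numbers $x_e$ for the edges and $y(i)$ for the vertices, initially zero. Perform the following steps, in an order given by a fixed rule, for as long as possible.
\begin{enumerate}
\item Take $v\in V$ and an edge $e$ with tail $i\notin V$, $i>v$, not yet tested against $v$. Test whether $e$ is $p$-open with head $v$, which has conditional probability $p\chi_vk(v,i)/(1-x_e)$. If so, add $i$ to $V$ and call $e$ \emph{used}. Otherwise increase $x_e$ by $p\chi_vk(v,i)$.
\item Take an unused edge $e$ with tail $l\in V$, not yet treated in a step of this kind. Reveal whether it is $p$-open, and if so add its head to $V$. In either case increase $y(i)$ by $pk(i,l)/(1-x_e)$ for all $i<l$. A vertex $i\notin V$ is added with conditional probability $\chi_i$ times this increment.
\end{enumerate}
At the end $V=\sC_p$. For $l\in\sC_p$ let $\mu_2(l)$ be the sum of $1/(1-x_e)$ over the unused edges with tail $l$. Then the final $y$ is the second entry of $p\K\mu$, and $x_e=x(i)$ for every edge with tail $i\notin\sC_p$.

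Fix a deterministic $w\in[0,p]\times[0,\infty)$. For a subset $F$ of the edges with tail $i$ put
$$X_{i,F}=\one_{i\notin V}\,e^{-\chi_i(w_2-y(i))^+}\prod_{e\in F}\frac1{1-x_e}\prod_{e\notin F}\Big(1\wedge\frac{1-w_1}{1-x_e}\Big),$$
where the products run over edges with tail $i$. In each step the factor following the indicator grows at most by the reciprocal of the probability that $i$ stays outside $V$. So $X_{i,F}$ is a supermartingale. It starts at $(1-w_1)^{m-|F|}e^{-\chi_iw_2}$. If $u(i)\ge w$ at the end, its final value is $\one_{i\notin\sC_p}(1-x(i))^{-|F|}$. Taking $F=\emptyset$ and $w_1=0$ shows that (a) fails with probability at most $\sum_i\exp(-\log^3(i\vee J))\le L^{-10}$.

Now fix a block $B$ with first element $j$. Put $K=\log^7j$ and $\tilde\chi_i=(1+w_2)\chi_i\wedge2\log^3i$. Let $(N_i)_{i\in B}$ be any one of the families
$$\chi_i(1-X_{i,\emptyset}),\qquad\sum_e\Big(\frac{\one_{e\text{ unused}}}{1-x_e}-X_{i,\{e\}}\Big),\qquad K-\tilde\chi_i^{\,2-|F|}X_{i,F},$$
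where $F$ consists of the first zero, one or two edges with tail $i$. These are submartingales with values in $[0,K]$.

We claim that $\prod_{i\in B}(1-\lambda N_i/K)$ is a supermartingale for $0<\lambda<1$. A step of the first kind changes only one factor. In a step of the second kind, let $r_i$ be the probability that $i$ is added. Let $g_i(1-h_i)$ and $g_i$ be the new values of its factor if it is or is not added, so that $h_i\in[0,1]$. At most one vertex is added. The new product therefore has mean $(1-\sum r_ih_i)\prod g_i\le\prod g_i(1-r_ih_i)$, which is at most the old product.

Take $\lambda=1-e^{-\vartheta}$ and use $e^{-\vartheta v}\le1-\lambda v$ on $[0,1]$. Markov's inequality gives
$$\mathbb P\Big(\sum_{i\in B}N_i(\mathrm{end})\le(1-\vartheta)\sum_{i\in B}N_i(0)-\Delta\Big)\le e^{-\vartheta\Delta/K}.$$
For $\vartheta=j^{-2\kappa}$ and $\Delta=|B|j^{6\kappa-1}$ this is at most $\exp(-j^\kappa)$.

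By~\eqref{lln}, integrated in $y$ if $w_2\le1$, the initial averages of the first two families are $(1+O(j^{-1/4}))f(w)$. If $u\ge w$ on $B$, their final values are the entries of $\mu$. If (a) holds as well, then $\tilde\chi_i=(1+w_2)\chi_i$ for $i\in B\setminus\sC_p$, and the third family controls the entries of $\hat D^p$. This proves~\eqref{lower} and~\eqref{upper} for the given $w$, with error terms of smaller order than stated.

Finally, take a union bound over all blocks and all $w\in j^{-2}\mathbb Z^2$ with $w_2\le j^C$, and round the true minimum down to this set. If its second entry exceeds $j^C$ and $C$ is large, then $B\subset\sC_p$ by (a). In that case~\eqref{upper} is trivial, and the truncation changes $f$ by $O(j^{-2})$. The failure probability is at most $\sum_{j\ge J}j^{C+5}\exp(-j^\kappa)\le L^{-10}$.
\end{proof}

Let $\sE_p\in\sH_p$ be the event that (a) and (b) hold at all grid levels up to $p$. Let $\sE=\sE_{\bar p}$, so that $\mathbb P(\sE)\to1$. On $\sE_p$ we have, by (a) and Lemma~\ref{env},
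\begin{equation}\label{early}
y(i)\ge R^c\text{ for all }i<J\quad\Longrightarrow\quad\hat D^p(i)=0\text{ for all }i<J .
\end{equation}
The next three subsections draw deterministic consequences from $\sE_p$. One of them, with $\Lambda=\Lambda(p)$, is
\begin{equation}\label{pos}
\bar\mu\ge e^{-C\Lambda}-n^{-1/2}\quad\text{on }[n/4,n].
\end{equation}

\subsection{Near the threshold: exponents below three}

Let $\gamma>\frac12$. For $\alpha\in[0,\infty)^2$ put
$$W=\frac{m(m-1)n^{2\gamma-1}}{2\gamma-1},\qquad\psi^p[\alpha](j)=\Big(\frac{\alpha_1}{S_{j-1}},\ \alpha_2bWj^{-\gamma}\Big),\qquad T=\begin{pmatrix}0&\tau-2\\1&0\end{pmatrix}.$$

\begin{lemma}\label{heavy}
Let $n\to\infty$ and $p\to0$ through grid levels. On $\sE_p$ we have~\eqref{pos} and
$$p\K\hat D^p\psi^p[\alpha]\le\psi^p[(T+o(1))\alpha],$$
with a deterministic error term. For $p=p_0$ the same inequality holds with $\hat D^0\one_{i>H}$ in place of $\hat D^p$.
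\end{lemma}

\begin{proof}
Let $I=\int_0^\infty v^{-\gamma}f_1(0,v^{-\gamma})\,dv$. Integration by parts gives
$$\int_0^\infty v^{-2\gamma}G_2(v^{-\gamma})\,dv=\frac{1-\gamma}\gamma I=(\tau-2)I .$$
Define $h$ by $h^{2\gamma-1}=Ib^2W$, so that $h\asymp ne^{-\Lambda}\ge R$. Choose the end $n'$ of a block with $h\ll n'\ll n$, and let
$$s=(n')^{1-\gamma}\wedge\sum_{i\le n'}i^{-\gamma}\mu_1(i).$$
Vertex $1$ ensures that $s\ge c$. For $j>n'$ we have $x(j)\ge(1-o(1))bsj^{\gamma-1}$, and this lower bound tends to zero. By~\eqref{lower},
$$\sum_{j>n'}j^{\gamma-1}\mu_2(j)\ge(1-o(1))bsW-O(1).$$
As $bW\to\infty$, it follows that $y(i)\ge(r/i)^\gamma$ for $i\le n'$, where $r^\gamma=(1-o(1))b^2Ws$. In particular $r\ge R^c$.

Applying~\eqref{lower} below $n'$ now gives $s\ge(1-o(1))I(r\wedge h)^{1-\gamma}$. Therefore $r^\gamma\ge(1-o(1))h^{2\gamma-1}(r\wedge h)^{1-\gamma}$, which forces $r\ge(1-o(1))h$. The resulting bound on $x$ gives~\eqref{pos}, and~\eqref{early} applies. Using~\eqref{upper} for the first two sums and $x\le p$ for the third,
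\begin{gather*}
b^2W\sum_ii^{-2\gamma}\hat D^p_{12}(i)\le b^2Wh^{1-2\gamma}\big((\tau-2)I+o(1)\big)=\tau-2+o(1),\\
b\sum_i\frac{\hat D^p_{11}(i)}i\le Cb\log\frac nh=o(1),\qquad\sum_i\frac{\hat D^p_{21}(i)}{S_{i-1}^2}\le(1+o(1))W .
\end{gather*}
These bounds yield the claim once the restrictions $i<j$ and $l>j$ in $\K$ are dropped. For $p=p_0$ we have $h\ll H$, and they hold for $\hat D^0\one_{i>H}$ directly by~\eqref{lln}.
\end{proof}

\subsection{Near the threshold: exponents three and above}

Let $\gamma\le\frac12$. For a matrix $Q\ge0$ with equal diagonal entries put
$$N_b[Q]=\begin{pmatrix}bQ_{11}-a&Q_{12}\\-b^2Q_{21}&a-bQ_{11}\end{pmatrix}.$$
This matrix has trace zero, and $N_b[A]^2$ is $-\omega^2$ times the identity. The solution of $F'=N_b[A]F$ with $F(0)=(0,1)$ is
\begin{equation}\label{free}
F_b(s)=\Big(\frac{\nu\sin\omega s}\omega,\ \frac{\sin\omega(\Lambda-s)}{\sin\omega\Lambda}\Big),\qquad\Lambda=\Lambda(p).
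\end{equation}
If $a=0$, then $\omega^2=-b^2$, the sines are hyperbolic, and $b\Lambda$ is constant. If $a>0$, then $\pi/\omega-\Lambda$ has a positive limit as $p\downarrow p_c$.

The matrix $N=N_{b_c}[A]$ is nilpotent. With $a_0=a-b_cm\ge0$ and $\Xi(P)=P_2-a_0P_1/\nu$, we have $NP=\Xi(P)(\nu,a_0)$ and $F_{b_c}(s)=(0,1)+s(\nu,a_0)$.

Suppose that $P'=N_{b_c}[Q(s)]P$ with $Q\le A$. As long as $P\ge0$ we have $-aP_1\le P_1'\le\nu\,\Xi(P)$ and $P_2'\ge a_0\Xi(P)$. Consequently
\begin{equation}\label{mono}
P(0)\ge0,\ \Xi(P(0))>0\quad\Longrightarrow\quad P\ge0,\text{ and }\Xi(P),\,P_2\text{ are nondecreasing}.
\end{equation}

\begin{lemma}\label{scatter}
Let $p\downarrow p_c$ along a sequence. Suppose that $|Q_b(s)-A|\le Ce^{-cs}$ and $Q_b(s)\to Q(s)\le A$ for $s\ge0$. Let $P_b$ and $P$ solve $P_b'=N_b[Q_b]P_b$ and $P'=N_{b_c}[Q]P$, with a common initial value $P(0)\ge0$ such that $\Xi(P(0))\ge\frac12$. Then $P_b\to P$ locally uniformly, and there are $\alpha_b\to\alpha\ge\frac12$ and $\zeta_b\to\zeta$ such that, uniformly along the sequence,
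$$P_b(s)=\alpha_bF_b(s-\zeta_b)+O(e^{-cs/2}),\qquad P(s)=\alpha F_{b_c}(s-\zeta)+O(e^{-cs/2}).$$
The first zero of the second entry of $P_b$ is at $\Lambda(p)+\zeta+o(1)$.
\end{lemma}

\begin{proof}
We have $|e^{\pm sN_b[A]}|\le C(1+s)e^{|\omega|s}$ and $\omega\to0$. So $Y_b(s)=e^{-sN_b[A]}P_b(s)$ solves a linear equation whose coefficients are $O(e^{-2cs/3})$ and converge pointwise. By Gronwall's inequality, $Y_b(s)=Y_b(\infty)+O(e^{-2cs/3})$, and $Y_b$ converges uniformly to $Y(s)=e^{-sN}P(s)$.

By~\eqref{mono}, $\alpha:=\Xi(Y(\infty))\ge\frac12$. Hence $Y(\infty)=\alpha F_{b_c}(-\zeta)$ for some $\zeta$. The implicit function theorem gives $Y_b(\infty)=\alpha_bF_b(-\zeta_b)$ with $(\alpha_b,\zeta_b)\to(\alpha,\zeta)$, and the expansions follow.

On any fixed interval the second entry of $P_b$ is eventually positive, by~\eqref{mono}. On $[0,\Lambda+1]$ the second entry of $F_b(s)$ has the sign of $\Lambda-s$ and modulus at least a constant times $|\Lambda-s|/\Lambda$. This locates the zero.
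\end{proof}

For all values of $\gamma$ we write $\phi^*(j)=(1,(n/j)^\gamma)$. The next lemma is the heart of the paper.

\begin{lemma}\label{front}
Let $\varepsilon\in(0,\frac1{10})$. There are constants $\Lambda_*,C$ such that, for large $n$ and every $p\ge p_0$ with $\Lambda=\Lambda(p)\ge\Lambda_*$, there is a deterministic function $\psi^p$ with the following properties. Define $\tilde p$ by $\Lambda(\tilde p)=\Lambda-2+\varepsilon$.
\begin{enumerate}
\item[(i)] Let $\hat D=\hat D^{p_1}$ for a grid level $p_1\in[p,\frac12]$ such that $\sE_{p_1}$ holds, or let $p=p_0$ and $\hat D=\hat D^0\one_{i>H}$. Then, for $0<\lambda<1$,
$$\sum_{l\ge1}(\lambda\tilde p\,\K\hat D)^l\psi^p\le\Big(\frac\lambda{1-\lambda}+C\sqrt\Lambda\Big)\psi^p .$$
In the first situation~\eqref{pos} holds as well.
\item[(ii)] If $\Lambda(p')=\Lambda-\varepsilon\ge\Lambda_*$, then $\psi^{p'}\le(1+\varepsilon^2)\psi^p$.
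\item[(iii)] We have $L^{-C}n^{-1/2}\phi^*(j)\le\psi^p(j)\le L^Cj^{-1/2}$ and $\psi^{p_0}(j)\ge L^{-C}j^{-1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to argue along an arbitrary sequence with $n\to\infty$ and $\Lambda\to\infty$. Fix a large $M$, depending on $\varepsilon$. Constants may depend on $M$ unless stated otherwise. Put
$$\eta(s)=\eta_0e^{-\kappa(s\vee0)},\qquad\eta_0=J^{-\kappa/2}\vee\Lambda^{-1/2}\to0 .$$

\emph{Step 1: the front.} Let $U$ solve
$$U_1'=-(1-\gamma)U_1+b(1-\eta)f_1(U),\qquad U_2'=-\gamma U_2-b(1-\eta)f_2(U),\qquad U(0)=(0,M),$$
up to the first zero $\ell$ of $U_2$. Then $0\le U_1\le p$ and $U_2\le Me^{-\gamma s}$. Since $b_cm\le a$, we also have $U_1'\le-U_1/3+CU_2$. Hence $|U|\le Ce^{-\gamma s/2}$, and clearly $|U'|\le C|U|$.

The function $P_b=M^{-1}e^{s/2}(U_1/b,U_2)$ solves $P_b'=N_b[Q_b]P_b$ with $Q_b=(1-\eta)\int_0^1D(rU)\,dr$. Set $Q_b=A$ beyond $\ell$. The equation for $(U_1/b,U_2)$ depends continuously on $(b,\eta_0)$, also at $b=0$. Let $U_*$ and $P$ correspond to $(b_c,0)$. By~\eqref{mono} the second entry of $U_*$ never vanishes, so $\ell\to\infty$. Lemma~\ref{scatter} applies, with limiting constants $\alpha,\zeta$, and gives $\ell=\Lambda+\zeta+o(1)$.

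Put $h=ne^{-\ell}\ge cR$, and identify a position $v>0$ with $s=\log(v/h)$. Then
\begin{equation}\label{fixed}
U=b\,\I\big[(1-\eta)f(U)\one_{[h,n]}\big]\quad\text{on }[h,n],
\end{equation}
and the right side equals $(0,Me^{-\gamma s})$ for $s<0$. Note that $v^{-\kappa}=o(\eta)$ uniformly in $v\ge J-1$.

\emph{Step 2: the cluster dominates the front.} Work at level $p_1$. Let $\vartheta$ be the largest number in $(0,1]$ such that
$$\bar\mu+j^{7\kappa-1}\ge\vartheta(1-\eta/2)f(U)\quad\text{on }[h,n],$$
where $j$ is the first element of the current block. Insert this in~\eqref{disc}, use~\eqref{fixed} and $p_1\ge p$, and add the contribution of vertex $1$. For $v\in[h,n]$, the minimum $w$ of $u$ on the block of $v$ satisfies
\begin{equation}\label{dom}
w\ge\vartheta U(v)-C\vartheta j^{-2\kappa}|U(v)|+b\,\big(cj^{\gamma-1},\,-Cj^{7\kappa-1}\big).
\end{equation}
Indeed, the additive errors cost $O(bJ^{7\kappa-\gamma}j^{\gamma-1})$ in the first entry, which vertex $1$ outweighs, and $O(bj^{7\kappa-1})$ in the second.

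The entries of $D$ are bounded above and below on $[0,\frac12]\times[0,M]$, and $7\kappa<\gamma$. So the last term of~\eqref{dom} has a nonnegative effect on $f$. By~\eqref{lower} and $f(\vartheta U)\ge\vartheta f(U)$ we obtain
$$\bar\mu+j^{7\kappa-1}\ge(1-2j^{-\kappa})\vartheta f(U)\ge\vartheta(1-\eta/4)f(U).$$
This contradicts maximality unless $\vartheta=1$. As $|U|\ge e^{-C\ell}$, we get~\eqref{pos}.

With $\vartheta=1$, the same computation gives $y\ge\frac12Me^{-\gamma s}$ for $s<0$. By~\eqref{early}, $\hat D$ vanishes below $J$. By~\eqref{upper} and~\eqref{dom},
\begin{equation}\label{star}
\overline{\hat D}\le D(U)+o(\eta)\quad(0\le s\le\ell),\qquad
\overline{\hat D}\le C_0\begin{pmatrix}e^{\gamma s}/M&e^{\gamma s}/M\\1&e^{\gamma s}/M\end{pmatrix}\quad(s<0),
\end{equation}
with $C_0$ independent of $M$. For $p=p_0$ these bounds also hold for $\hat D^0\one_{i>H}$. This follows from~\eqref{lln}, because $h\asymp R$ and $A-D(U)=O(e^{-\gamma s/2})=o(\eta)$ for $s\ge\log R$.

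\emph{Step 3: the linearised equation.} Let $\tilde D=D(U)+\eta$ on $[0,\ell]$ and $\tilde D=A+\eta$ beyond $\ell$. Solve
$$\Phi'=N_{\tilde b}[\tilde D]\Phi,\qquad\Phi(0)=\Big(\frac{M^{-1/2}}{1-\gamma},\,1\Big).$$
Lemma~\ref{scatter} applies with $Q=D(U_*)$. Denote the limiting solution by $\Phi_*$ and its constants by $\alpha',\zeta'$.

The limiting equation of Step 1 is autonomous. Differentiating it shows that $V=P/2-P'$ solves the same linear equation as $\Phi_*$. Since $N^2=0$,
$$V(s)=\tfrac\alpha2e^{-2N}F_{b_c}(s-\zeta)+O(e^{-cs})=\tfrac\alpha2F_{b_c}(s-\zeta-2)+O(e^{-cs}).$$
The determinant $\det(\Phi_*,V)$ is constant, because the equation has trace zero. At infinity its modulus is $\frac12\alpha\alpha'\nu|\zeta'-\zeta-2|$. At zero it tends to $0$ as $M\to\infty$, since
$$V(0)=\big(-f_1(0,M)/M,\ \gamma+b_cf_2(0,M)/M\big).$$
As $\alpha,\alpha'\ge\frac12$, we can fix $M$ so that $|\zeta'-\zeta-2|<\varepsilon/2$. The first zero $\tilde\ell$ of $\Phi_2$ then satisfies
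\begin{equation}\label{room}
\tilde\ell-\ell\to\varepsilon+\zeta'-\zeta-2>\varepsilon/2 .
\end{equation}

\emph{Step 4: a supersolution.} On $[0,\tilde\ell]$ put $\varphi=e^{-s/2}(\tilde b\Phi_1,\Phi_2)$ and $g=\tilde D\varphi$. Put $g=(M^{-1/2},M^{-1/4})$ for $s<0$ and $g=0$ for $s>\tilde\ell$. The differential equation and the boundary values say that $\varphi=\tilde b\,\I g$. We use this identity to extend $\varphi$, and with it $\Phi$ and $\Phi_*$, to $s<0$:
\begin{equation}\label{left}
\Phi(s)=\Big(\frac{M^{-1/2}}{1-\gamma}e^{s/2},\ e^{as}\Big(1+\frac{\tilde bM^{-1/4}}\gamma(1-e^{\gamma s})\Big)\Big).
\end{equation}

For small $c$, the block averages of $(1+c\eta)\hat D\varphi$ are at most $(1-c\eta)g$. For $s\ge0$ this follows from~\eqref{star} and $|\varphi'|\le C|\varphi|$. For $s<0$ it holds because~\eqref{star} bounds these averages by $(M^{-1},M^{-1/2})$ times a constant independent of $M$. Writing $\M=\tilde p\,\K\hat D$, we get from~\eqref{disc}
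$$\M\big((1+c\eta)\varphi\big)\le\tilde b\,\I\big[(1-c\eta/2)g\big]+o(\eta)\,\tilde bg .$$
On $[0,\tilde\ell]$ both entries of $g$ are of order $|\varphi|$. By~\eqref{room}, $\eta g$ therefore varies by a bounded factor within distance $\varepsilon/4$ of any $s\le\ell$. So $\I[\eta g]\ge c'\eta g$ for $s\le\ell$, and
\begin{equation}\label{super}
\M\big((1+c\eta)\varphi\big)\le\varphi\quad\text{on }\{1,\dots,n\}.
\end{equation}

\emph{Step 5: conclusion.} The second entry of $\Phi_*$ is nondecreasing on $\mathbb R$, by~\eqref{mono}, \eqref{left} and $b_c\le a$. The first entry is positive, increasing outside a compact set, and unbounded. It therefore becomes nondecreasing after adding a fixed continuous function $\varpi\ge0$ of compact support. Define
$$\psi^p(j)=j^{-1/2}\big(\tilde b(\Phi_1+\varpi)(s),\ \Phi_2(s)\big),\qquad s=\log(j/h).$$
Then $h^{1/2}\psi^p=\varphi+\varphi^0$ with $0\le\eta_0\varphi^0\le C\eta\varphi$. By~\eqref{super} we have $\M\varphi\le\varphi$ and $\M\varphi^0\le C\eta_0^{-1}(\varphi-\M\varphi)$. Telescoping gives $\sum_{l\ge1}\M^l\varphi^0\le C\sqrt\Lambda\,\varphi$, which proves (i).

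Take a large $s_0$. On $(-\infty,s_0]$ the entrywise ratio of $\Phi$ and $\Phi_*$ tends to one uniformly. On $[s_0,\ell]$, by Lemma~\ref{scatter} and~\eqref{room}, $\Phi$ equals $\alpha'F_{\tilde b}(s-\zeta'+o(1))$ up to a relative error that is small when $s_0$ is large. Together with~\eqref{free} and~\eqref{left} this gives (iii).

For (ii), note that the limits $\Phi_*,\zeta,\zeta',\alpha'$ do not depend on the sequence. Passing from $p$ to $p'$ at a fixed $j$ decreases $s$ by $\varepsilon+o(1)$. It multiplies $\tilde b$ and the corresponding $\omega$ by $1+o(1)$. For $s\le s_0$, monotonicity of the limit gives $\psi^{p'}\le(1+o(1))\psi^p$.

For $s>s_0$ the argument $r$ of $F_{\tilde b}$ changes by a factor $1+O(1/s_0)$. The distance $\Lambda(\tilde p)-r=\log(n/j)+\tilde\ell-\ell+o(1)$ changes by a factor $1+o(1)$. If $a=0$, then~\eqref{free} shows that both entries of $F_{\tilde b}(r)$ change by a factor $1+O(1/s_0)+o(1)$. If $a>0$, the same follows after using $\sin v=\sin(\pi-v)$ to express each entry through the smaller of $r$ and $\Lambda(\tilde p)-r$. Taking $s_0$ large proves (ii).
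\end{proof}

\subsection{Away from the threshold}

We return to general $\gamma\in(0,1)$.

\begin{lemma}\label{far}
For every $p_*>p_c$ there is $\rho=\rho(p_*)\in(0,\frac14)$, not depending on $\bar p$, such that for large $n$ and all grid levels $p\in[p_*,\bar p]$, on $\sE_p$,
$$\sum_{l\ge1}\big((1+\rho)p\K\hat D^p\big)^l\phi^*\le C\phi^* .$$
\end{lemma}

\begin{proof}
Apply~\eqref{pos} at a grid level below $p_*$ for which $\Lambda$ is large but bounded. At that level $y(j)\ge c(n/j)^\gamma$ for $j\le n/2$. So all vertices below $J$ belong to the cluster, and $\bar\mu_1\ge c$ on every block by~\eqref{lower}. Hence $x(j)\ge c_0>0$ for all $j\ge2$. This bound persists at higher levels because $x$ increases with $p$.

At level $p$, \eqref{lower} now gives $\bar\mu\ge(1-o(1))f(w)\ge c$ on all blocks. Therefore $1+y(j)\asymp(n/j)^\gamma$. On each block we have $u\le(1+o(1))w+o(1)$.

Let $w$ range over the compact set $[c_0,1]\times[0,\infty]$, with $D(w)w=0$ at $w_2=\infty$. As $m\ge2$, the function $f_1$ is strictly concave along rays. So $(D(w)w)_1\le(1-2c_1)f_1(w)$ for some $c_1>0$. Put $\Theta=\operatorname{diag}(1-c_1,1)$. Then $(D(w)\Theta w)_2<f_2(w)$, since either $D_{21}(w)>0$ or the left side vanishes. By compactness there is $\rho>0$, depending only on $c_0$, such that
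$$D(w)(\Theta w+\rho)\le(1-3\rho)\,\Theta f(w).$$

Take $\varphi=\Theta u+\rho$, so that $\varphi\asymp\phi^*$. By~\eqref{upper}, the block averages of $\hat D^p\varphi$ are at most $(1-3\rho+o(1))\Theta\bar\mu$. Applying~\eqref{disc} to $\hat D^p\varphi$ and to $\mu\one_{i\ge J}$ gives
$$p\K\hat D^p\varphi\le(1-2\rho)\Theta u+o(1)\le(1-2\rho)\varphi .$$
Summing the geometric series completes the proof.
\end{proof}

We now fix $\bar p=1-\frac14\rho(\frac12)$.

\subsection{The depth of a typical vertex}

For $\theta\in(0,1)$ let $p(\theta)$ be the largest grid level with $\Lambda\ge\theta L$, and let $p(0)=1$. Let $d_\theta(i)$ be the number of edges on the tree path from $i$ to $1$ that lie inside $\sC_{p(\theta)}$. Thus $d_0(i)=d(i,1)$. Define
$$\Gamma(r,t)=\frac{(2\gamma-1)(\tau-2)e^{2t}}{1-(\tau-2)e^{2t}}\ \text{ in case (I)},\qquad\Gamma(r,t)=\frac1{2-tr^q/c_*}\ \text{ in cases (II), (III)}.$$
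The value $\Gamma_0=\Gamma(r,0)$ is $1-\gamma$ in case (I) and $\frac12$ otherwise. Let $\mathfrak c$ be the limit claimed in Theorem~\ref{main}. Differentiating at $t=0$ gives
\begin{equation}\label{rate}
I_\theta(t):=\int_\theta^1\big(\Gamma(r,t)-\Gamma_0\big)\,dr=\tfrac12\mathfrak c\,(1-\theta^{q+1})\,t+O(t^2).
\end{equation}

\begin{lemma}\label{mgf}
There is $t_0>0$ such that, for $|t|\le t_0$ and $\theta\in[0,1)$,
$$\E\Big[\one_{\sE}\,\frac1n\sum_{i=1}^n\chi_i\exp\big(tL^{-q}d_\theta(i)\big)\Big]\le n^{I_\theta(t)+o(1)} .$$
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$. For consecutive grid levels $p<p'$ put $z=\exp(tL^{-q})$ if $p'\le p(\theta)$, and $z=1$ otherwise. Starting from $\phi^1=\phi^*/n$ and moving down the grid, we construct deterministic functions $\phi^p$ such that, on $\sE_p$,
\begin{equation}\label{back}
\phi^{p'}+\frac{p'-p}{p'}\sum_{l\ge1}(zp'\K\hat D^p)^l\phi^{p'}\le\phi^p ,
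\end{equation}
and such that
\begin{equation}\label{size}
\frac{\log\|\phi^p\|_\infty}L\le-\Gamma_0+\int_0^{\Lambda(p)/L}\Gamma(r,t\one_{r\ge\theta})\,dr+O(\varepsilon)+o(1).
\end{equation}
Here $\Lambda(p)$ is read as zero above a fixed level $p_*>p_c$, chosen below.

\emph{Levels $p\ge p_*$.} We take $\phi^p$ to be a multiple of $\phi^*$. In each step, including the last one to $p'=1$, we have $zp'/p\le1+\rho$ for the relevant $\rho$. In cases (II) and (III) this holds since $z\to1$, and in case (I) it holds for small $t_0$. By Lemma~\ref{far}, the multiple need only grow by a factor $1+C(p'-p)$ per step. So $\phi^p\le C\phi^*/n$.

\emph{Levels $p<p_*$, case (I).} Choose first $p_*$ and then $t_0$ so small that $z(T+o(1))$, with the error term of Lemma~\ref{heavy}, has spectral radius bounded away from one. Write $\xi=z^2(\tau-2)$. The matrix
$$\operatorname{diag}(0,1)+\sum_{l\ge1}(zT)^l=\frac1{1-\xi}\begin{pmatrix}\xi&z(\tau-2)\\z&1\end{pmatrix}$$
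has the eigenvector $\alpha=(z(\tau-2),1)$ with eigenvalue $\frac{1+\xi}{1-\xi}$. We take $\phi^p$ to be a multiple of $\psi^p[\alpha]$. At the top of the range the multiple $Cn^{-\gamma}$ suffices.

Since $\psi^{p'}[\alpha]=\psi^p[(\alpha_1,\alpha_2p'/p)]$, Lemma~\ref{heavy} gives~\eqref{back} if the multiple grows by the factor $1+L^{-5}(\frac{1+\xi}{1-\xi}+o(1))$ per step. The error term is bounded, and it tends to zero uniformly where $\Lambda\ge\sqrt L$. The single change of $z$ costs a constant factor. Now~\eqref{size} follows from $\|\psi^p[\alpha]\|_\infty\le Cpn^{2\gamma-1}$ and $\log(1/p)=(\gamma-\frac12)\Lambda$.

\emph{Levels $p<p_*$, cases (II) and (III).} Let $t_0=1$, and let $\Lambda(p_*)$ be large in terms of $\varepsilon$. Let $\hat p\le p$ be the largest level with $\Lambda(\hat p)\in\Lambda(p_0)-\varepsilon\mathbb N_0$. We take $\phi^p$ to be a multiple of $\psi^{\hat p}$. By Lemma~\ref{front}(iii), the multiple $L^Cn^{-1/2}$ suffices at the top of the range. By (ii), the changes of $\hat p$ cost a total factor of at most $(1+\varepsilon^2)^{L/\varepsilon}\le n^\varepsilon$.

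Apply (i) at $\hat p$, with $p_1=p$ and $\lambda=zp'/\tilde p$. By~\eqref{speed},
$$\frac\lambda{1-\lambda}\le\frac1{\log(1/\lambda)}\le\frac1{(2-3\varepsilon)c_*\Lambda^{-q}-\log z},\qquad\frac{p'-p}{p'}\le(1+\varepsilon)c_*\Lambda^{-q}\big(\Lambda(p)-\Lambda(p')\big).$$
So the logarithm of the multiple need only grow at rate $\Gamma(\Lambda/L,L^q\log z)+O(\varepsilon)$ per unit of $\Lambda$. This gives~\eqref{size}.

\emph{The initial level.} Put $Z(i)=\exp(tL^{-q}d_\theta(i))$ and $z=\exp(tL^{-q})$. Split $zp_0\K\hat D^0=\M_>+\M_\le$ according to whether the argument of $\hat D^0$ exceeds $H$. Let $\mathcal R=\sum_{l\ge0}\M_>^l$. Lemmas~\ref{heavy} and~\ref{front}(i) give $\mathcal R\phi^{p_0}\le L^C\phi^{p_0}$.

We also have $\M_\le\phi^{p_0}\le L^C\phi^{p_0}$. In case (I) this follows as in the last step of the proof of Lemma~\ref{heavy}, because $b^2W\le L$. In the other cases it follows from Lemma~\ref{front}(iii) and $k(i,j)\le Cj^{-1/2}$.

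Count self-avoiding paths from vertex $1$ as in Lemma~\ref{step}, with $p=0$ and $p'=p_0$. Such a path visits at most $H$ vertices of index at most $H$. Hence
\begin{equation}\label{start}
\E\langle\phi^{p_0},Z\sigma^{p_0}\rangle\le\sum_{r\le H}\big\langle\mathcal R(\M_\le\mathcal R)^r\phi^{p_0},\sigma^0\big\rangle\le L^{CH}\|\phi^{p_0}\|_\infty\le n^{I_\theta(t)+O(\varepsilon)+o(1)} .
\end{equation}

By Lemma~\ref{step} and~\eqref{back}, the process $\langle\phi^p,Z\sigma^p\rangle$, set to zero after the first level at which $\sE_p$ fails, is a supermartingale along the grid. On $\sE$ its final value is at least $\frac1n\sum_i\chi_iZ(i)$. Since $\varepsilon$ was arbitrary, the lemma follows.
\end{proof}

By~\eqref{lln} with $r=0$ and $y=L$, we have $\chi_{o_1}\ge1/L$ with high probability. Apply Markov's inequality to Lemma~\ref{mgf}, with $t$ of either sign, and use~\eqref{rate}. For every $\varepsilon>0$ and $0<t\le t_0$,
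$$\mathbb P\Big(\sE,\ \chi_{o_1}\ge\tfrac1L,\ \Big|\frac{d_\theta(o_1)}{L^{q+1}}-\frac{\mathfrak c}2(1-\theta^{q+1})\Big|>\varepsilon\Big)\le n^{-\varepsilon t+O(t^2)+o(1)} .$$
Choosing $t$ small shows that
\begin{equation}\label{depth}
\frac{d_\theta(o_1)}{L^{q+1}}\toP\frac{\mathfrak c}2\,(1-\theta^{q+1})\qquad\text{for all }\theta\in[0,1).
\end{equation}
Taking $t=t_0$ and $\theta=0$, and using $\chi_i\ge cn^{-C}$, gives in the same way
\begin{equation}\label{height}
\max_id(i,1)\le CL^{q+1}\quad\text{with high probability}.
\end{equation}

\subsection{Two typical paths}

\begin{lemma}\label{apart}
Let $\theta\in(0,1)$. With high probability, the tree paths from $o_1$ and $o_2$ to $1$ enter $\sC_{p(\theta)}$ at different vertices.
\end{lemma}

\begin{proof}
Use the functions $\phi^p$ of the last proof, with $t=0$ and $\varepsilon$ small. Put $c_2=(1-\theta)\Gamma_0/2$. By~\eqref{size}, $\|\phi^p\|_\infty\le n^{-c_2}$ for $p\ge p(\theta)$.

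For $v\in\sC_{p(\theta)}$ let $T_v$ be the set of vertices $i$ with $d(i,1)\le L^5$ whose path enters $\sC_{p(\theta)}$ at $v$. Put $Y^p_v=\langle\phi^p,\one_{T_v}\sigma^p\rangle$. We claim that, for consecutive grid levels $p(\theta)\le p<p'$ and on $\sE_p$,
\begin{equation}\label{second}
\E\big[(Y^{p'}_v)^2\mid\sH_p\big]\le(Y^p_v)^2+L^Cn^{-c_2}Y^p_v .
\end{equation}

As in Lemma~\ref{step}, write $Y_v^{p'}$ as a sum over \emph{items}. An item is a $p'$-open tree path of length between $0$ and $L^5$ that starts in $T_v\cap\sC_p$ and then stays outside $\sC_p$, possibly together with a $p'$-closed edge whose tail is the end $i$ of the path. It contributes $\phi^{p'}_1(i)/(1-p')$ if it includes a closed edge, and $\chi_i\phi^{p'}_2(i)$ otherwise. We bound the probability of an item by the probability that its edges have the prescribed heads and states. By~\eqref{back}, the contributions weighted with these probabilities sum to at most $Y_v^p$.

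For two items without a common edge these events are independent, so such pairs contribute at most $(Y_v^p)^2$. Pairs of equal items contribute at most $CLn^{-c_2}Y_v^p$.

Two different items with a common edge both lie in the tree. So they agree up to some vertex $i\notin\sC_p$ and use different edges afterwards. Given the first item there are at most $L^5$ choices of $i$. The continuations of the second item have total expected contribution at most
$$C(1+\chi_i)\Big|\sum_{l\ge0}(p'\K\hat D^p)^l\phi^{p'}(i)\Big|\le CL^6\|\phi^p\|_\infty ,$$
by~\eqref{back} and $(p'-p)/p'\ge L^{-5}/2$. This proves~\eqref{second}.

At the first level we have $Y_v^{p(\theta)}\le CLn^{-c_2}$. By~\eqref{start} and the supermartingale property, $\E[\one_{\sE_p}\sum_vY_v^p]\le n^{c_2/2}$ at all levels. Summing~\eqref{second} over $v$ and over at most $L^6$ levels gives $\E[\one_{\sE}\sum_v(Y_v^1)^2]\le L^Cn^{-c_2/2}$. Since $Y_v^1\ge\frac1n\sum_{i\in T_v}\chi_i$,
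$$\mathbb P\big(\sE,\ \chi_{o_1}\wedge\chi_{o_2}\ge1/L,\ o_1,o_2\in T_v\text{ for some }v\big)\le L^{C+2}n^{-c_2/2}\to0 .$$
By~\eqref{height}, the sets $T_v$ cover all vertices with high probability.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{profile}]
Let $o$ be the vertex at which the tree paths from $o_1$ and $o_2$ to $1$ merge. By Lemma~\ref{apart}, $d(o,1)\le d_\theta(o_1)$ with high probability for every $\theta<1$. Letting $\theta\uparrow1$ in~\eqref{depth} shows that $d(o,1)/L^{q+1}\to0$ in probability.

For $\theta\in[0,1)$, the number of edges of the path from $o_1$ to $o_2$ inside $\sC_{p(\theta)}$ is with high probability $d_\theta(o_1)+d_\theta(o_2)-2d(o,1)$. Divided by $L^{q+1}$, this converges in probability to $\mathfrak c\,(1-\theta^{q+1})$.

The case $\theta=0$ gives the limits in Theorem~\ref{main}. Together with~\eqref{height} it also gives the statement on the diameter. The levels in Theorem~\ref{profile} satisfy $\Lambda(p_n)\sim\theta L$. They therefore lie eventually between $p(\theta+\varepsilon)$ and $p(\theta-\varepsilon)$ for every small $\varepsilon>0$, and Theorem~\ref{profile} follows by monotonicity.
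\end{proof}

\end{document}
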